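\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{AbcTheorem}{Theorem}
\renewcommand{\theAbcTheorem}{\Alph{AbcTheorem}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\SComm}{SComm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
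\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bF}{\mathbf F}
\newcommand{\SC}{\mathrm S\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On property (T) for commensurators of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-abelian free group of finite rank. We prove that the $p$-commensurator $\Comm_p(F)$ has Kazhdan's property (T). More generally, a set $\cS$ of finite simple groups determines a subgroup $\Comm_\cS(F)$ of the commensurator of $F$, and we show that this subgroup has property (T) if and only if $\cS$ is finite and consists of cyclic groups.

We deduce that the groups $S_m(F)$ of Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel are simple Kazhdan groups for all $m\geq2$ and all ranks at least $4$. We also deduce that every non-abelian free pro-$p$ group of finite rank is open in a simple locally compact Kazhdan group. The latter groups do not act properly on any building of finite dimension.
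\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and overview}

The commensurator $\Comm(G)$ of a group $G$ consists of the isomorphisms between finite index subgroups of $G$, two of them being identified if they agree on a subgroup of finite index. For $G=\Z^d$ one gets $\mathrm{GL}_d(\mathbb Q)$. Allowing only subgroups which are open in the pro-$p$ topology gives the $p$-commensurator $\Comm_p(G)$, which for $\Z^d$ is $\mathrm{GL}_d(\Z[1/p])$.

Let $F$ be a non-abelian free group of finite rank. Recent work shows that the commensurators of $F$ have very few normal subgroups. Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel \cite{BELRVW} proved that $\Comm_p(F)$ has a simple subgroup $\SComm_p(F)$ of index at most $2$. Building on their work, Le Boudec \cite{LB} proved that the commutator subgroup of $\Comm(F)$ is simple and that the abelianization is free abelian of infinite rank.

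This suggests comparing these groups with arithmetic groups, and the first thing to decide is whether they behave as in rank one or as in higher rank. There is evidence for both. The group $\Comm_p(F)$ commensurates a free subgroup, as $\mathrm{PSL}_2(\Z[1/p])$ does. It also contains the groups $\Aut(F_N)$, which have Kazhdan's property (T) for $N\geq5$ by \cite{KNO,KKN}. In this paper we show that $\Comm_p(F)$ itself has property (T), and we determine how far inside $\Comm(F)$ this rigidity extends.

\subsection{Commensurators with property (T)}

\begin{Definition}
Let $\cS$ be a non-empty set of isomorphism classes of finite simple groups. A subgroup $V$ of $F$ is an \emph{$\cS$-subgroup} if there is a chain $V=A_k\lhd\dots\lhd A_0=F$, $k\geq0$, with all factors in $\cS$. We denote by $\Comm_\cS(F)$ the group of elements of $\Comm(F)$ which are represented by an isomorphism between two $\cS$-subgroups. If $\cS=\{C_p:p\in\pi\}$ for a set of primes $\pi$, we write $\Comm_\pi(F)$.
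\end{Definition}

The set $\cS=\{C_p\}$ gives $\Comm_p(F)$, and the set of all finite simple groups gives $\Comm(F)$.

\begin{AbcTheorem}\label{thmA}
Let $F$ be a non-abelian free group of finite rank. Then $\Comm_\cS(F)$ has property (T) if and only if $\cS$ is finite and all its members are cyclic. In particular, $\Comm_p(F)$ has property (T) for every prime $p$.
\end{AbcTheorem}

Finite generation of $\Comm_p(F)$ is not assumed in the proof. It is one of the conclusions.

\subsection{Finitely generated simple Kazhdan groups}

For $m\geq2$, let $A_m(F)$ and $S_m(F)$ be the subgroups of $\Comm(F)$ generated by the groups $\Aut(H)$ and $\SAut(H)$, respectively, where $H\lhd F$ and $F/H$ is cyclic of order $m$. These finitely generated groups were introduced in \cite{BELRVW}. It is shown there that $S_m(F)$ is simple when the rank of $F$ is that of a suitable congruence subgroup of $\mathrm{PSL}_2(\Z)$, and simplicity is expected in every rank \cite[Theorem~6.7, Remark~6.9]{BELRVW}.

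\begin{AbcTheorem}\label{thmB}
Let $F$ be a free group of finite rank at least $4$, let $m\geq2$, and let $\pi$ be the set of primes dividing $m$. The following hold:
\begin{enumerate}
\item $A_m(F)=\Comm_\pi(F)$.
\item $S_m(F)$ is simple, has property (T), and contains a copy of $\Aut(F_N)$ for every $N$.
\end{enumerate}
\end{AbcTheorem}

Earlier sources of infinite simple Kazhdan groups include quotients of hyperbolic groups \cite{Gr} and Kac--Moody groups \cite{CR}. See also the recent paper \cite{FSS} on Brin--Thompson groups.

\subsection{Simple locally compact Kazhdan groups}

Let $\bF$ be the pro-$p$ completion of $F$. Then $\Comm(\bF)$ is a totally disconnected locally compact (tdlc) group. The closure $\SC_p(F)$ of $\SComm_p(F)$ in $\Comm(\bF)$ is abstractly simple and has $\bF$ as an open subgroup \cite[Theorem~9.8]{BELRVW}.

\begin{AbcTheorem}\label{thmC}
For every prime $p$ and every non-abelian free group $F$ of finite rank, the simple tdlc group $\SC_p(F)$ has property (T). It admits no continuous proper action on a contractible simplicial complex of finite dimension.
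\end{AbcTheorem}

The non-discrete simple tdlc Kazhdan groups that we are aware of act properly on buildings. The main examples are the algebraic groups of higher rank over local fields and certain complete Kac--Moody groups \cite{DJ}. Theorem~\ref{thmC} provides examples of a different kind. Since Kazhdan groups are compactly generated, it also gives a positive answer to \cite[Question~1]{BELRVW}, which goes back to \cite{BEW} and asks for a compactly generated simple group with an open free pro-$p$ subgroup.

\subsection{Outline of the proof}

Suppose that $\Comm_p(F)$ acts isometrically on a Hilbert space, and let $F=U_0>U_1>\cdots$ be a tower of cyclic covers of degrees $p^k$. Each group $\Aut(U_k)$ has fixed points. We compare two estimates.

Going down the tower costs a polynomial factor. If $\Aut(U_0)$ and $\Aut(U_1)$ move a point by at most $D$, then $\Aut(U_k)$ moves it by at most $Ck^5D$, even though the rank of $U_k$ is exponential in $k$ (Section~\ref{sec:down}). Going up the tower gains an exponential factor. Averaging fixed points over the normal subgroups of index $p$ shrinks the distance between consecutive levels by a factor $5/6$ at each step (Section~\ref{sec:up}). A round trip therefore halves $D$, and iteration produces a fixed point.

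The one deep result that we use is the spectral gap for $\SAut(F_N)$ of Kaluba, Kielak and Nowak \cite{KKN}, whose proof is computer-assisted. Section~\ref{sec:uniform} turns it into a Kazhdan constant independent of $N$ for a larger generating set, in the spirit of Kassabov's work on $\mathrm{SL}_N$ \cite{Ka}. The use of finite projective geometries in Section~\ref{sec:up} is modelled on Garland's method \cite{Ga,DJ}. The proof that non-abelian factors destroy property (T) relies on Wielandt's theory of subnormal subgroups \cite{Wi}, and refines the count of composition factors in \cite{BELRVW,LB}.

\medskip
\noindent\textbf{Notations.} Automorphisms are composed as functions. Hilbert spaces are real, and actions on them are affine and isometric. For distinct elements $x,y$ of a basis of a free group, the \emph{Nielsen transformations} $R_{xy}\colon x\mapsto xy$ and $L_{xy}\colon x\mapsto yx$ fix the other basis elements. The group $\SAut$ consists of the automorphisms with determinant $1$ on the abelianization.

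\section{Preliminaries}

\subsection{The groups $\Comm_\cS(F)$}

As in \cite[\S2]{BELRVW}, we view $F$ and the groups $\Aut(V)$, for $V$ of finite index in $F$, as subgroups of $\Comm(F)$. We have $[f]v[f]^{-1}=f(v)$ for $v$ in the domain of $f$. Hence $V$ has trivial centralizer in $\Comm(F)$, and its normalizer is $\Aut(V)$.

A subnormal subgroup of a simple group is trivial or the whole group. It follows that the intersection of two $\cS$-subgroups is an $\cS$-subgroup of each of them. So $\Comm_\cS(F)$ is indeed a group, and $\Comm_\cS(V)=\Comm_\cS(F)$ for every $\cS$-subgroup $V$. By the Schreier formula, two $\cS$-subgroups are conjugate in $\Comm_\cS(F)$ if and only if they have the same index.

Let $V$ be free of finite rank $N\geq2$ and let $q>1$ be squarefree. The set $\cN_q(V)$ of normal subgroups of $V$ with quotient $C_q$ is a product of projective spaces:
\begin{equation}\label{eq:proj}
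\cN_q(V)=\prod_{p\mid q}\mathbb P(\Hom(V,\mathbb F_p)).
\end{equation}
The group $\SAut(V)$ maps onto $\prod_{p\mid q}\mathrm{SL}_N(\mathbb F_p)$. Hence it is transitive on $\cN_q(V)$, and also on the ordered pairs of elements which differ in every coordinate.

\subsection{Displacement}

A countable group has property (T) if and only if each of its actions on a Hilbert space has a fixed point \cite[Theorem~2.12.4]{BHV}. Given an action of $G$ on $\cH$, a point $\xi\in\cH$ and a subset $S\subseteq G$, put
\[
|S|_\xi=\sup_{g\in S}\|g\xi-\xi\|.
\]
Then $|S^{-1}|_\xi=|S|_\xi$ and $|ST|_\xi\leq|S|_\xi+|T|_\xi$. If a subgroup $K$ has a fixed point, then it has one in the closed convex hull of $K\xi$. Therefore
\begin{equation}\label{eq:disp}
\dist(\xi,\Fix K)\leq|K|_\xi\leq2\dist(\xi,\Fix K).
\end{equation}

\begin{Lemma}\label{lem:abelian}
Let $B$ be a countable abelian group, $J$ a finite set and $A=B^J$. For $Y\subseteq J$ let $A_Y\leq A$ consist of the functions which are constant on $Y$ and trivial off $Y$. If $A$ acts on $\cH$ with a fixed point, then $|A|_\xi\leq3\max_Y|A_Y|_\xi$ for all $\xi\in\cH$.
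\end{Lemma}

\begin{proof}
Take a fixed point as the origin and complexify. Let $\lambda$ be the spectral measure of $\xi$ on the dual group $\widehat B^J$. For $K\leq A$, the number $\dist(\xi,\Fix K)^2$ is the $\lambda$-measure of the set of characters which are non-trivial on $K$. Suppose that $\chi=(\chi_j)$ is a character with $\chi_i\neq1$. Then $\chi$ cannot be trivial on both $A_Y$ and $A_{Y\triangle\{i\}}$. So the average of $\dist(\xi,\Fix A_Y)^2$ over all $Y$ is at least $\frac12\dist(\xi,\Fix A)^2$. Now apply \eqref{eq:disp}.
\end{proof}

\subsection{Permutations of a product}

The next fact is classical in the theory of switching networks \cite{Be}.

\begin{Lemma}\label{lem:routing}
Every permutation $\rho$ of a finite set $Z=Z_0\times\dots\times Z_k$ is a product of $2k+1$ permutations each of which changes only one coordinate. These coordinates can be taken to be $0,1,\dots,k,\dots,1,0$, in this order.
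\end{Lemma}

\begin{proof}
Let $z\mapsto z'$ be the projection to $Z'=Z_1\times\dots\times Z_k$. On two copies of $Z'$, form the bipartite multigraph with one edge from $z'$ to $(\rho z)'$ for each $z\in Z$. It is $|Z_0|$-regular, so by K\"onig's theorem it has a proper edge colouring $c\colon Z\to Z_0$. Then
\[
z\mapsto(c(z),z')\mapsto(c(z),(\rho z)')\mapsto\rho z
\]
is a factorization of $\rho$ into three permutations. The outer two change only coordinate $0$. The middle one is a family of permutations of $Z'$, and we apply induction to all its members at once.
\end{proof}

\section{A uniform Kazhdan constant for $\SAut(F_N)$}\label{sec:uniform}

Fix a basis of the free group $F_N$, and let $\cT$ be the set of its $2N(N-1)$ Nielsen transformations.

\begin{Theorem}[Kaluba--Kielak--Nowak]\label{thm:KKN}
There is $c>0$ with the following property. If $N\geq6$ and $v$ is a vector in an orthogonal representation of $\SAut(F_N)$ with no non-zero invariant vectors, then
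\[
\sum_{\nu\in\cT}\|\nu v-v\|^2\geq cN\|v\|^2 .
\]
In particular, $\SAut(F_N)$ and $\Aut(F_N)$ have property (T).
\end{Theorem}

The left-hand side is the quadratic form of the Laplacian considered in \cite{KKN}. Its spectral gap is positive for $N\geq 6$ by \cite[Theorem~1]{KKN}. The linear lower bound comes from \cite[Proposition~4.1, Corollary~4.2]{KKN}, which are applied there to $\SAut(F_N)$ for $N\geq7$.

Call two elements of $\cT$ \emph{disjoint} if they involve four distinct basis elements. A \emph{matching} is a set of pairwise disjoint elements of $\cT$.

\begin{Proposition}\label{prop:matching}
There is an absolute constant $C_0$ such that for every $N\geq6$, every action of $\SAut(F_N)$ on a Hilbert space and every point $\xi$,
\[
|\SAut(F_N)|_\xi\leq C_0\max_\mu|\la\mu\ra|_\xi ,
\]
where $\mu$ ranges over all matchings.
\end{Proposition}

\begin{proof}
Take the fixed point nearest to $\xi$ as the origin. Then $\xi$ lies in the orthogonal complement of the invariant vectors, and we restrict to this subrepresentation. For $\nu\in\cT$, let $Q_\nu$ be the orthogonal projection onto the complement of the $\nu$-fixed vectors. Note that $\|\nu v-v\|\leq2\|Q_\nu v\|$.

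Choose a matching $\mu$ with $h=\lfloor N/2\rfloor$ elements uniformly at random. It contains a given element with probability $\alpha$, and two given disjoint elements with probability $\beta$, where
\[
\alpha=\frac h{2N(N-1)},\qquad\beta=\frac{h(h-1)}{4N(N-1)(N-2)(N-3)} .
\]
Since $N\geq6$, we have $\frac1{4N}\leq\alpha\leq\frac3{8N}$ and $\beta\leq3\alpha^2$. Put
\[
H_\mu=\sum_{\nu\in\mu}Q_\nu,\qquad H=\E H_\mu=\alpha\sum_{\nu\in\cT}Q_\nu .
\]
By Theorem~\ref{thm:KKN} we have $H\geq c/16$, so $H$ is invertible. Let $w=H^{-1}\xi$.

Let $\Sigma$ be the sum of $\la Q_\nu w,Q_{\nu'}w\ra$ over the ordered disjoint pairs $(\nu,\nu')$. Each $\nu$ fails to be disjoint from at most $8N$ elements, itself included. Expanding $\|Hw\|^2$, we get
\[
\alpha^2\Sigma\leq\|Hw\|^2+8N\alpha^2\sum_\nu\|Q_\nu w\|^2\leq\|Hw\|^2+3\la Hw,w\ra .
\]
Hence
\[
\E\|H_\mu w\|^2=\la Hw,w\ra+\beta\Sigma\leq3\|Hw\|^2+10\la Hw,w\ra\leq(3+160/c)\|\xi\|^2 .
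\]
Let $P_\mu$ be the projection onto the $\la\mu\ra$-fixed vectors. Then $H_\mu P_\mu=0$, and $\|(1-P_\mu)\xi\|\leq|\la\mu\ra|_\xi$ by \eqref{eq:disp}. Therefore
\[
\|\xi\|^2=\E\la\xi,H_\mu w\ra=\E\la(1-P_\mu)\xi,H_\mu w\ra\leq\max_\mu|\la\mu\ra|_\xi\cdot\sqrt{3+160/c}\;\|\xi\| .
\]
Since $|\SAut(F_N)|_\xi\leq2\|\xi\|$, the result follows.
\end{proof}

\section{Automorphisms of cyclic covers}\label{sec:down}

In this section $F$ has rank $d\geq4$ and basis $s,x_1,\dots,x_{d-1}$. We fix $m\geq2$, let $\pi$ be the set of primes dividing $m$, and put $\Gamma=\Comm_\pi(F)$. The letter $n$ denotes a divisor of a power of $m$.

Define $\sigma\colon F\to\Z$ by $\sigma(s)=1$ and $\sigma(x_a)=0$. Let $V_n=\sigma^{-1}(n\Z)$, and write $x_{a,i}=s^ix_as^{-i}$ for $i\in\Z$. The group $V_n$ has basis $\{s^n\}\cup X_n$, where
\[
X_n=\{x_{a,i}:1\leq a\leq d-1,\ 0\leq i<n\}.
\]
Let $E_n=\la X_n\ra$, which has rank at least $6$ if $n\geq2$. We regard $\Aut(E_n)$ as a subgroup of $\Aut(V_n)$ fixing $s^n$. Its elements preserve $\sigma|_{V_n}$, so
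\begin{equation}\label{eq:nested}
\Aut(E_n)\leq\Aut(V_{n'})\quad\text{whenever } n\mid n'.
\end{equation}

\begin{Proposition}\label{prop:down}
There is $C=C(d,m)$ with the following property. Let $\Gamma$ act on a Hilbert space, let $\xi$ be a point, and put
\[
D(\xi)=|\Aut(F)\cup\Aut(V_m)|_\xi .
\]
Then $|\Aut(V_n)|_\xi\leq Ck^5D(\xi)$ for all $k\geq1$ and all divisors $n$ of $m^k$.
\end{Proposition}

For the proof we fix the action and $\xi$, and write $|\cdot|$ for $|\cdot|_\xi$ and $D$ for $D(\xi)$. The symbol $\lesssim$ denotes an inequality up to a factor depending only on $d$ and $m$.

\subsection{Periodic transvections}

Let $a\neq b$, and let $f\colon\Z\to\Z$ have period $n$. Define $R_{ab}(f),L_{ab}(f)\in\SAut(E_n)$ by
\[
R_{ab}(f)\colon x_{a,i}\mapsto x_{a,i}\,x_{b,i}^{f(i)},\qquad L_{ab}(f)\colon x_{a,i}\mapsto x_{b,i}^{f(i)}\,x_{a,i},
\]
the generators $x_{c,i}$ with $c\neq a$ being fixed. Since $s^n$ is fixed, these formulas hold for all $i\in\Z$. So the resulting elements of $\Gamma$ do not depend on the chosen period. Each of them is conjugate to $R_{13}(\pm f)$ by an automorphism of $F$ which permutes and inverts the $x_a$. If $f$ takes only the values $0$ and $1$, a direct check gives
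\begin{equation}\label{eq:steinberg}
R_{13}(fg)=R_{12}(f)^{-1}R_{23}(g)R_{12}(f)R_{23}(g)^{-1}.
\end{equation}

The following element shifts the base $m$ digits of the index $i$.

\begin{Lemma}\label{lem:shift}
There is $t\in\Gamma$ with $|t|\leq2D$ such that $t^{-1}R_{12}(f)t=R_{12}(f^\uparrow)$ for every $f$ of period $m^k$, $k\geq0$, where $f^\uparrow(i)=f(\lfloor i/m\rfloor)$.
\end{Lemma}

\begin{proof}
Let $y=x_3$, and let $\theta\in\Aut(F)$ exchange $s$ and $y$. The group $\theta(V_m)$ has a basis consisting of $y^m$ and the elements $y^isy^{-i}$ and $y^ix_ay^{-i}$, where $a\neq3$ and $0\leq i<m$. So the following rules define an isomorphism $t\colon V_m\to\theta(V_m)$:
\begin{gather*}
s^m\mapsto s,\qquad x_{3,0}\mapsto y^m,\qquad x_{3,i}\mapsto y^isy^{-i}s^{-1}\quad(0<i<m),\\
x_{a,i}\mapsto y^ix_ay^{-i}\quad(a\neq3,\ 0\leq i<m).
\end{gather*}
As $\theta^{-1}t\in\Aut(V_m)$, we have $|t|\leq2D$. Also $\sigma\circ t=\sigma/m$, so $t$ maps $V_{m^{k+1}}$ into $V_{m^k}$.

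We check that $t\circ R_{12}(f^\uparrow)=R_{12}(f)\circ t$ on generators of $V_{m^{k+1}}$. Both sides send $s^{m^{k+1}}$ to $s^{m^k}$. If $a\geq3$, then $t(x_{a,i})$ lies in $\la s,x_3,\dots,x_{d-1}\ra\cap\ker\sigma$. This subgroup is generated by the $x_{c,j}$ with $c\geq3$, so $R_{12}(f)$ fixes it pointwise. Finally, for $a\in\{1,2\}$, $j\in\Z$ and $0\leq i<m$,
\[
t(x_{a,mj+i})=x_{3,j}^{\,i}\,x_{a,j}\,x_{3,j}^{-i}.
\]
Since $f^\uparrow(mj+i)=f(j)$, the two sides agree on these elements too.
\end{proof}

\begin{Lemma}\label{lem:transv}
Let $\ell_k$ be the supremum of $|R_{ab}(f)|$ and $|L_{ab}(f)|$ over all $a\neq b$ and all $f$ of period $m^k$. Then $\ell_k\lesssim k^4D$ for $k\geq1$.
\end{Lemma}

\begin{proof}
Clearly $\ell_1\leq D$. Fix $k$, let $J=\Z/m^k\Z$, and let $B$ be the group of functions $\Z\to\Z$ of period $m^k$. For $Y\subseteq J$ put $f_Y(i)=1_Y(\lfloor i/m^k\rfloor)$. By Lemma~\ref{lem:shift},
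\[
|R_{12}(f_Y)|=|t^{-k}R_{12}(1_Y)t^k|\leq\ell_k+4kD .
\]
So \eqref{eq:steinberg} gives $|R_{13}(f_Yg)|\leq4\ell_k+8kD$ for all $g\in B$.

Let $A$ be the group of all $R_{13}(h)$ with $h$ of period $m^{2k}$. Cutting $h$ into blocks of length $m^k$ identifies $A$ with $B^J$, and then $A_Y=\{R_{13}(f_Yg):g\in B\}$. The group $A$ has a fixed point, because $\Aut(V_{m^{2k}})$ has property (T). Lemma~\ref{lem:abelian} gives $|A|\leq12\ell_k+24kD$. Conjugating by $\Aut(F)$, we obtain
\[
\ell_{2k}\leq12\ell_k+26kD .
\]
By induction, $\ell_k\leq7k^4D$ when $k$ is a power of $2$. The sequence $(\ell_k)$ is non-decreasing, so the lemma follows.
\end{proof}

\subsection{The groups $\SAut(E_n)$}

A \emph{lift} of a permutation $\rho$ of $X_n$ is an element of $\Aut(E_n)$ which sends each $x\in X_n$ to $\rho(x)^{\pm1}$.

\begin{Lemma}\label{lem:perm}
Let $n=m^k$ with $k\geq1$. Every permutation of $X_n$ has a lift $\phi$ with $|\phi|\lesssim k^5D$.
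\end{Lemma}

\begin{proof}
Suppose that $I$ and $I+e$ are subsets of $\{0,\dots,n-1\}$, and consider the involution
\[
\rho(a,b,I,e)=\prod_{i\in I}(x_{a,i}\ \ x_{b,i+e}),
\]
where we require $I\cap(I+e)=\emptyset$ if $a=b$. We claim that it has a lift of displacement $\lesssim k^4D$.

Suppose that $a\neq b$, and extend $1_I$ with period $n$. The element
\[
R_{ab}(1_I)\,R_{ba}(-1_I)\,L_{ab}(1_I)
\]
sends $x_{a,i}\mapsto x_{b,i}$ and $x_{b,i}\mapsto x_{a,i}^{-1}$ for $i\in I+n\Z$, and fixes all other $x_{c,j}$. The automorphism $x_b\mapsto s^ex_bs^{-e}$ of $F$ sends $x_{b,i}$ to $x_{b,i+e}$ for all $i$. Conjugating by it, we obtain a lift of $\rho(a,b,I,e)$ of displacement at most $3\ell_k+2D$. Further, $\rho(a,a,I,e)$ is the conjugate of $\rho(b,a,I,e)$ by $\rho(a,b,I,0)$. So the claim follows from Lemma~\ref{lem:transv}.

Writing $i$ in base $m$ identifies $X_n$ with $\{1,\dots,d-1\}\times\{0,\dots,m-1\}^k$. By Lemma~\ref{lem:routing}, it suffices to express a permutation which changes only one coordinate as a product of boundedly many involutions $\rho(a,b,I,e)$.

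Such a permutation is a family, indexed by the other coordinates, of permutations of a set of size $d-1$ or $m$. Fix a finite sequence of transpositions of this set such that every permutation of it is the product of a subsequence. We are then reduced to a permutation which exchanges two given values $u,u'$ of the coordinate in some fibres and is trivial in the others. For the first coordinate this is some $\rho(u,u',I,0)$. For the digit of weight $m^j$ it is a product, over all $a$, of involutions $\rho(a,a,I_a,(u'-u)m^j)$.
\end{proof}

\begin{Lemma}\label{lem:En}
Let $n=m^k$ with $k\geq1$. Then $|\SAut(E_n)|\lesssim k^5D$.
\end{Lemma}

\begin{proof}
Every matching for the basis $X_n$ is a union of at most $d$ matchings with at most $n$ elements each. So by Proposition~\ref{prop:matching} it suffices to bound $|\la\mu\ra|$ when $\mu$ has at most $n$ elements. Choose a permutation of $X_n$ which carries the ordered pairs involved in $\mu$ to pairs of the form $(x_{1,i},x_{2,i})$. Let $\phi$ be a lift of it as in Lemma~\ref{lem:perm}. Every element of $\phi\la\mu\ra\phi^{-1}$ has the form $R_{12}(f)L_{12}(g)$ with $f$ and $g$ of period $n$. Hence $|\la\mu\ra|\leq2|\phi|+2\ell_k\lesssim k^5D$.
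\end{proof}

\subsection{The remaining generator}

\begin{Lemma}\label{lem:z}
For every $n\geq2$ we have $|\Aut(V_n)|\lesssim|\SAut(E_n)|+D$.
\end{Lemma}

\begin{proof}
Write $G=\SAut(E_n)$, $z=s^n$ and $x=x_{1,0}$. Call a subset of $\Gamma$ \emph{small} if it lies in a product of boundedly many copies of $G$ and $\Aut(F)$, with a bound independent of $n$.

Let $\alpha\in\Aut(F)$ send $x_1$ to $x_1s^n$ and fix the other generators. On $V_n$ it sends each $x_{1,i}$ to $x_{1,i}z$. Let $\gamma\in G$ send $x_{1,i}$ to $x_{1,i}x^{-1}$ for $0<i<n$ and fix the rest of $X_n$. Then $\gamma^{-1}\alpha\gamma=R_{xz}$, so $R_{xz}$ is small. So is $L_{xz}$, whose inverse is a $G$-conjugate of $R_{xz}$.

Let $\beta\in\Aut(F)$ send $s$ to $x_1s$ and fix the $x_a$. Put $w_i=x_{1,0}x_{1,1}\cdots x_{1,i-1}$. Then
\[
\beta(x_{a,i})=w_ix_{a,i}w_i^{-1}\quad(0\leq i<n),\qquad\beta(z)=w_nz .
\]
Thus $\beta$ agrees on $E_n$ with some $\beta_0\in G$, and $\beta\beta_0^{-1}$ fixes $E_n$ pointwise and sends $z$ to $w_nz$. The element $w_n$ belongs to a basis of $E_n$, so some $G$-conjugate of $\beta\beta_0^{-1}$ equals $L_{zx}$. It follows that $\tau=L_{xz}L_{zx}^{-1}R_{xz}$ is small. It sends $x$ to $z$ and $z$ to $x^{-1}$.

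Let $\mu$ be a matching for the basis $\{z\}\cup X_n$. All its elements lie in $G$, except possibly for one element $\nu$ involving $z$. A suitable $G$-conjugate of $\la\nu\ra$ is generated by a Nielsen transformation not involving $x$, and conjugating further by $\tau$ puts it inside $G$. So $\la\mu\ra$ is small, and Proposition~\ref{prop:matching} gives $|\SAut(V_n)|\lesssim|G|+D$.

Finally, some element of $\Aut(F)$ restricts to an automorphism of $V_n$ of determinant $-1$. As in \cite[Lemma~4.3]{BELRVW}, take $x_1\mapsto x_1^{-1}$ if $n$ is odd, and $x_1\mapsto sx_1s^{-1}$ if $n$ is even.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:down}]
Lemmas~\ref{lem:En} and~\ref{lem:z} settle the case $n=m^k$. If $n\geq2$ divides $m^k$, then $\SAut(E_n)\leq\Aut(V_{m^k})$ by \eqref{eq:nested}, and we apply Lemma~\ref{lem:z} again. The case $n=1$ is trivial.
\end{proof}

\begin{Corollary}\label{cor:gen}
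The group $\Gamma$ is generated by $\Aut(F)$ and $\Aut(V_m)$.
\end{Corollary}

\begin{proof}
Let $\Lambda$ be the subgroup that they generate. Apply Proposition~\ref{prop:down} to $\ell^2(\Gamma/\Lambda)$, with $\xi$ the indicator function of the trivial coset. Here $D(\xi)=0$, so $\Lambda$ contains every $\Aut(V_n)$.

Let $\cS=\{C_p:p\in\pi\}$. For $p\in\pi$, the group $\Aut(V_n)$ is transitive on $\cN_p(V_n)$, and this set contains $V_{np}$. By induction along a chain, every $\cS$-subgroup of index $n$ is therefore $\Lambda$-conjugate to $V_n$. Any $g\in\Gamma$ conjugates some $\cS$-subgroup to another one of the same index $n$. Hence $g\in\Lambda\Aut(V_n)\Lambda=\Lambda$.
\end{proof}

\section{Averaging over subgroups}\label{sec:up}

We keep the notation of Section~\ref{sec:down}. In addition we assume that
\begin{equation}\label{eq:rank}
m\text{ is squarefree}\qquad\text{and}\qquad2^{d-1}>256\,|\pi| .
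\end{equation}
Write $U_j=V_{m^j}$ and $\cN(V)=\cN_m(V)$. Let $\cL_j$ be the set of subgroups of $\Gamma$ conjugate to $U_j$. If $V\in\cL_j$, then $\cN(V)\subseteq\cL_{j+1}$. Fix an action of $\Gamma$ on a Hilbert space $\cH$.

\begin{Definition}
A \emph{section of level $j$} is a $\Gamma$-equivariant map $\eta\colon\cL_j\to\cH$. If $j\geq1$, its \emph{average} is the section $\eta'$ of level $j-1$ defined by
\[
\eta'(V)=\frac1{|\cN(V)|}\sum_{W\in\cN(V)}\eta(W),
\]
and we put $\delta(\eta)=\|\eta(W)-\eta'(V)\|$, where $V\in\cL_{j-1}$ and $W\in\cN(V)$.
\end{Definition}

The group $\Gamma$ is transitive on such pairs $(V,W)$, so $\delta(\eta)$ is well defined. Since the normalizer of $U_j$ is $\Aut(U_j)$, the map $\eta\mapsto\eta(U_j)$ is a bijection from the sections of level $j$ onto $\Fix\Aut(U_j)$.

\begin{Proposition}\label{prop:up}
If $\eta$ is a section of level $j\geq2$, then $\delta(\eta')\leq\frac56\,\delta(\eta)$.
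\end{Proposition}

\begin{proof}
Let $U=U_{j-2}$ and $\delta=\delta(\eta)$. For an $\cH$-valued function on a finite set, $\Var$ denotes the mean square distance from its mean. Thus $\delta(\eta')^2=\Var(\eta'|_{\cN(U)})$.

Let $\cW$ be the set of normal subgroups of $U$ with quotient $C_m\times C_m$. In terms of \eqref{eq:proj}, an element of $\cW$ is a choice of a projective line in each factor of $\cN(U)$, and inclusion of subgroups corresponds to incidence. For $V\in\cN(U)$ let
\[
\cW_V=\{W\in\cW:W\leq V\}\subseteq\cN(V),
\]
and let $\tilde\eta(V)$ be the mean of $\eta$ over $\cW_V$.

\smallskip
\emph{Step 1: $\|\tilde\eta(V)-\eta'(V)\|\leq\delta/8$.}
For $p\in\pi$, the restriction map $\Hom(U,\mathbb F_p)\to\Hom(V,\mathbb F_p)$ has one-dimensional kernel, and $\cW_V$ is the product of the projective spaces of the images of these maps. So both $\cW_V$ and $\cN(V)$ are products of $|\pi|$ sets, each with at least $2^{d-1}-1\geq256|\pi|$ elements. In either product, two independent uniformly chosen elements agree in some coordinate with probability at most $1/256$.

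The vectors $u_W=\eta(W)-\eta'(V)$, for $W\in\cN(V)$, have norm $\delta$ and mean $0$. Their inner products are invariant under $\Aut(V)$. So $\la u_W,u_{W'}\ra$ takes a single value $\gamma$ on the pairs which differ in every coordinate. It follows that the squared norm of the mean of the $u_W$, taken over either product, is within $2\delta^2/256$ of $\gamma$. The mean over $\cN(V)$ is $0$. Hence the mean over $\cW_V$ has squared norm at most $\delta^2/64$.

\smallskip
\emph{Step 2: $\Var(\tilde\eta)\leq\delta^2/2$.}
Give $\cW$ and $\cN(U)$ the uniform probability measures. Let $T\colon L^2(\cW)\to L^2(\cN(U))$ be the operator of averaging over the sets $\cW_V$. Then $TT^*$ is a tensor product, over $p\in\pi$, of random walks on projective spaces. Each walk moves from a point to a random line through it, and then to a random point of that line. It stays put with probability $1/(p+1)$, and otherwise moves to a uniformly chosen different point. Its eigenvalue on functions of mean zero therefore lies in $[0,\frac1{p+1}]$.

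So $\|Tf\|^2\leq\frac13\|f\|^2$ whenever $f$ has mean zero. Working in coordinates, we get the same bound for $\cH$-valued functions. Thus $\Var(\tilde\eta)\leq\frac13\Var(\eta|_\cW)$. On the other hand,
\[
\Var(\eta|_\cW)=\Var(\tilde\eta)+\E_V\Var(\eta|_{\cW_V})\leq\Var(\tilde\eta)+\delta^2,
\]
because $\eta(\cW_V)$ lies at distance $\delta$ from the point $\eta'(V)$. Step 2 follows.

\smallskip
Since $\sqrt{\Var}$ is a seminorm, the two steps give $\delta(\eta')\leq(\frac1{\sqrt2}+\frac18)\delta\leq\frac56\delta$.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}

\subsection{Finitely many cyclic factors}

Let $\pi$ be a non-empty finite set of primes, and let $m$ be their product. Replacing $F$ by some $V_{m^j}$ does not change $\Gamma=\Comm_\pi(F)$, so we may assume \eqref{eq:rank}. In particular $d\geq10$. Let $\Gamma$ act on a Hilbert space. By Theorem~\ref{thm:KKN}, the number $D(\xi)=|\Aut(U_0)\cup\Aut(U_1)|_\xi$ is finite for every $\xi$.

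Let $C$ be as in Proposition~\ref{prop:down}. Fix $k\geq2$ so large that $K=Ck^5$ satisfies
\[
6K(5/6)^{k-1}\leq1/2 .
\]
We claim that for every $\xi$ there is a point $\xi'$ such that
\begin{equation}\label{eq:halve}
\|\xi'-\xi\|\leq19K\,D(\xi)\qquad\text{and}\qquad D(\xi')\leq\tfrac12D(\xi).
\end{equation}

Write $D=D(\xi)$. By Proposition~\ref{prop:down}, the groups $\Aut(U_{k-1})$ and $\Aut(U_k)$ move $\xi$ by at most $KD$. By \eqref{eq:disp}, there is a section $\eta_k$ of level $k$ with $\|\eta_k(U_k)-\xi\|\leq KD$. Let $\eta_{k-1},\dots,\eta_0$ be its successive averages.

Every $W\in\cN(U_{k-1})$ is conjugate to $U_k$ under $\Aut(U_{k-1})$, so $\|\eta_k(W)-\xi\|\leq2KD$. Hence $\|\eta_{k-1}(U_{k-1})-\xi\|\leq2KD$, and $\delta(\eta_k)\leq3KD$. Proposition~\ref{prop:up} now gives
\[
\|\eta_j(U_j)-\eta_{j-1}(U_{j-1})\|=\delta(\eta_j)\leq3(5/6)^{k-j}KD\qquad(1\leq j\leq k).
\]
Put $\xi'=\eta_0(U_0)$. Summing over $j$ yields the first inequality in \eqref{eq:halve}. The point $\xi'$ is fixed by $\Aut(U_0)$, and it is at distance $\delta(\eta_1)$ from a point fixed by $\Aut(U_1)$. So $D(\xi')\leq2\delta(\eta_1)\leq D/2$, which proves the claim.

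Iterating \eqref{eq:halve} produces a Cauchy sequence. The function $D$ is $2$-Lipschitz, so it vanishes at the limit. By Corollary~\ref{cor:gen}, the limit is fixed by $\Gamma$. Hence $\Gamma$ has property (T). \qed

\subsection{Infinitely many cyclic factors}

Let $\pi$ be an infinite set of primes. We show that $\Comm_\pi(F)$ is not finitely generated, and so does not have property (T). Compare \cite{BB} for the case of $\Comm(F)$.

Otherwise $\Comm_\pi(F)=\Comm_{\pi_0}(F)$ for some finite $\pi_0\subseteq\pi$. Let $p\in\pi\setminus\pi_0$, and let $x$ be a basis element of $F$. By \cite[Lemma~6.4]{BELRVW}, some $g\in\Comm_p(F)$ conjugates $x$ to $x^p$. Represent $g$ by an isomorphism $A\to B$ between subnormal subgroups with factors $C_r$, $r\in\pi_0$. Then $A\cap\la x\ra=\la x^a\ra$ and $B\cap\la x\ra=\la x^b\ra$, where $a,b>0$ are prime to $p$. Since $x^a$ is not a proper power in $A$, its image $x^{pa}$ is not a proper power in $B$. So $b=pa$, a contradiction. \qed

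\subsection{A non-abelian factor}

Suppose that $\cS$ contains a non-abelian group $S$, and let $\Gamma=\Comm_\cS(F)$. We construct an action of $\Gamma$ with no fixed point.

Let $\cL$ be the set of $\Gamma$-conjugates of $\cS$-subgroups of $F$. A \emph{factor} is a pair $(V,W)$ with $V\in\cL$, $W\lhd V$ and $V/W\cong S$. A \emph{refinement} of $(V,W)$ is a factor $(V',V'\cap W)$, where $V'$ is an $\cS$-subgroup of $V$ with $V'W=V$.

If two subnormal subgroups $V',V''$ of $V$ map onto $V/W$, then so does $V'\cap V''$. Indeed, induction along subnormal series reduces this to the case where both are normal. In that case $[V',V'']\leq V'\cap V''$, and $S$ is perfect. Thus any two refinements of a factor have a common refinement, and having a common refinement is an equivalence relation. Let $\Omega$ be the $\Gamma$-set of its classes. For $A\in\cL$, let $\Omega(A)$ be the set of classes of factors $(V,W)$ in which $V$ is an $\cS$-subgroup of $A$. We need three facts.
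\begin{enumerate}
\item[(a)] \emph{The class of $(V,W)$ is not in $\Omega(W)$, and factors $(V,W)$ and $(\tilde V,W)$ with $V\neq\tilde V$ are inequivalent.} Both statements hold because $V'W=V$ for every refinement $(V',W')$ of $(V,W)$.

\item[(b)] \emph{If $B$ is an $\cS$-subgroup of $A$, then $\Omega(A)\setminus\Omega(B)$ is finite.} We may assume that $B\lhd A$ and $A/B$ is simple. Let $(V,W)$ be a factor with $V$ an $\cS$-subgroup of $A$. If $V\cap B\not\leq W$, then $(V\cap B,W\cap B)$ refines $(V,W)$, so the class is in $\Omega(B)$. Otherwise $V/(V\cap B)$ is a non-trivial subnormal subgroup of $A/B$. Then $VB=A$ and $W=V\cap B$, so $(V,W)$ refines $(A,B)$.

\item[(c)] \emph{$\Omega(F)$ is infinite.} Since $S$ is $2$-generated, there is an infinite chain $F=A_0\rhd A_1\rhd\cdots$ with all quotients isomorphic to $S$. By (a), its factors lie in distinct classes.
\end{enumerate}

By (b), the permutation action of $\Gamma$ on functions preserves the affine Hilbert space $1_{\Omega(F)}+\ell^2(\Omega)$. Suppose that it has a fixed point $\phi$. Let $(V,W)$ be a factor with $V$ an $\cS$-subgroup of $F$.

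We claim that $V$ has infinitely many conjugates under $\Aut(W)$. If not, a finite index subgroup of $\Aut(W)$ centralizes the finite subgroup $V/W$ of $\Out(W)$. Then $V/W$ acts on $H_1(W,\mathbb Q)$ by scalars, and hence trivially. This is impossible, since the coinvariants have dimension $\rk V<\rk W$.

By (a), the $\Aut(W)$-orbit of the class of $(V,W)$ is therefore an infinite set disjoint from $\Omega(W)$. The function $\phi$ is constant on this orbit, and $\phi-1_{\Omega(W)}\in\ell^2(\Omega)$ by (b). So $\phi$ vanishes at the class of $(V,W)$. We have shown that $\phi=0$ on $\Omega(F)$. By (c), this contradicts $\phi-1_{\Omega(F)}\in\ell^2(\Omega)$. The proof of Theorem~\ref{thmA} is complete. \qed

\section{Simple Kazhdan groups}

We quote three results from \cite{BELRVW}. Here $\SComm_p(F)$ is the group generated by the $\SAut(V)$, with $V$ open in the pro-$p$ topology.
\begin{enumerate}
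\item[(i)] $\SComm_p(F)$ is simple and has index at most $2$ in $\Comm_p(F)$ (Theorem~9.1 and Corollary~7.5).
\item[(ii)] $A_m(F)=\la\Aut(F),\Aut(V_m)\ra$, and $S_m(F)$ has index at most $2$ in $A_m(F)$ (Lemma~6.2).
\item[(iii)] If $(\rk F,m)\neq(2,2)$, then the only normal subgroup of $S_m(F)$ containing a finite index subgroup of $F$ is $S_m(F)$ itself (Proposition~6.5).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Part (1) follows from (ii) and Corollary~\ref{cor:gen}. Property (T) passes to subgroups of finite index, so $S_m(F)$ has it by Theorem~\ref{thmA}.

Let $p\in\pi$. The infinite simple group $\SComm_p(F)$ lies in $\Comm_\pi(F)$, and hence in its finite index subgroup $S_m(F)$. Thus $S_m(F)$ contains $\SAut(F_M)$ for arbitrarily large $M$, and this group contains a copy of $\Aut(F_N)$ whenever $N<M$.

Let $K$ be a non-trivial normal subgroup of $S_m(F)$. Choose $[f]\in K$ and $v$ in the domain of $f$ with $f(v)\neq v$. Then $f(v)v^{-1}=[f]v[f]^{-1}v^{-1}$ is a non-trivial element of $K\cap F$. By (i), the subgroup $K$ contains $\SComm_p(F)$, and in particular it contains $F$. By (iii), $K=S_m(F)$.
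\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Theorem~\ref{thmA} and (i), the discrete group $\SComm_p(F)$ has property (T). It is dense in $\SC_p(F)$, so $\SC_p(F)$ has property (T) as well \cite[Theorem~1.3.4]{BHV}.

Let $V\leq F$ be open in the pro-$p$ topology, with basis $y_0,\dots,y_r$ and closure $\mathbf V\leq\bF$. The transformations $R_{y_iy_0}$, $1\leq i\leq r$, generate a subgroup isomorphic to $\Z^r$. This subgroup acts faithfully on the abelianization of $\mathbf V$. So it meets the open subgroup $\mathbf V$ trivially, and it is discrete in $\SC_p(F)$. In a continuous proper action on a contractible simplicial complex it would act freely, which forces the dimension to be at least $r$. Since $r$ can be arbitrarily large, the complex cannot have finite dimension.
\end{proof}

\section{Questions}

Section~\ref{sec:down} uses three generators besides $s$. This is no restriction for Theorems~\ref{thmA} and~\ref{thmC}, but it leaves two ranks out of Theorem~\ref{thmB}.

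\begin{Question}
Does $A_m(F)=\Comm_\pi(F)$ hold when $F$ has rank $2$ or $3$?
\end{Question}

Our arguments use Hilbert space geometry at every step. Higher rank groups over non-archimedean local fields satisfy much stronger fixed point properties, a line of work which begins with \cite{La}.

\begin{Question}
Does every isometric action of $\Comm_p(F)$ on a uniformly convex Banach space have a fixed point?
\end{Question}

\begin{thebibliography}{BELRVW}

\bibitem[BELRVW]{BELRVW} Y. Barnea, M. Ershov, A. Le Boudec, C. D. Reid, M. Vannacci and T. Weigel, \emph{On commensurators of free groups and free pro-$p$ groups}, arXiv:2507.04120.

\bibitem[BEW]{BEW} Y. Barnea, M. Ershov and T. Weigel, \emph{Abstract commensurators of profinite groups}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[BB]{BB} L. Bartholdi and O. Bogopolski, \emph{On abstract commensurators of groups}, J. Group Theory 13 (2010).

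\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[Be]{Be} V. E. Bene\v s, \emph{Mathematical theory of connecting networks and telephone traffic}, Academic Press, 1965.

\bibitem[CR]{CR} P.-E. Caprace and B. R\'emy, \emph{Simplicity and superrigidity of twin building lattices}, Invent. Math. 176 (2009).

\bibitem[DJ]{DJ} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).

\bibitem[FSS]{FSS} F. Fournier-Facio, R. Sauer and E. Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, arXiv:2610.09524.

\bibitem[Ga]{Ga} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).

\bibitem[Gr]{Gr} M. Gromov, \emph{Hyperbolic groups}, in: Essays in group theory, Springer, 1987.

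\bibitem[KKN]{KKN} M. Kaluba, D. Kielak and P. W. Nowak, \emph{On property (T) for $\Aut(F_n)$ and $\mathrm{SL}_n(\Z)$}, Ann. of Math. 193 (2021); arXiv:1812.03456.

\bibitem[KNO]{KNO} M. Kaluba, P. W. Nowak and N. Ozawa, \emph{$\Aut(F_5)$ has property (T)}, Math. Ann. 375 (2019).

\bibitem[Ka]{Ka} M. Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math. 170 (2007).

\bibitem[La]{La} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).

\bibitem[LB]{LB} A. Le Boudec, \emph{Free abelian quotients of commensurators}, arXiv:2609.35323.

\bibitem[Wi]{Wi} H. Wielandt, \emph{Eine Verallgemeinerung der invarianten Untergruppen}, Math. Z. 45 (1939).

\end{thebibliography}

\end{document}
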